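\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SH}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sw}{\mathsf{s}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\GL}{\textup{GL}}

\title[A positive self-dual basis of the spherical DAHA]{Harish-Chandra series and a positive self-dual basis of the spherical double affine Hecke algebra}
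\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a basis of the spherical double affine Hecke algebra of type $\GL_N$, and of every simply laced type, which has positive structure constants and is permuted by $\GL_2(\Z)$. In particular it is stable under Cherednik's duality anti-involution. The basis contains the monomial symmetric functions and the Macdonald operators. We obtain it from the self-dual Harish-Chandra series solution of the bispectral problem. The Birkhoff factorizations of this series give a family of embeddings of the algebra into completed quantum tori, and the basis spans the cone of elements that are positive in all of these embeddings.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $R$ be an irreducible simply laced root system with Weyl group $W$ and weight lattice $L$. In type $A_{N-1}$ we also allow the lattice $L=\Z^N$ of $\GL_N$. Let $\SH$ be the associated spherical double affine Hecke algebra, with generic parameters written as
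\[
q=v^2,\qquad t=-v\tau .
\]
The group $\GL_2(\Z)$ acts on $\SH$ by automorphisms and anti-automorphisms. The action is generated by conjugation with the Gaussian and by Cherednik's \cite{C} duality anti-involution. We construct a basis $\{\vartheta_\gamma\}$ of $\SH$, labelled by the $W$-orbits in $L\oplus L$, such that
\begin{equation}\label{intro}
\begin{split}
\vartheta_\gamma\vartheta_{\gamma'}&\in\sum_{\gamma''}\Z_{\geq0}[v^{\pm1/n_L},\tau^{\pm1}]\,\vartheta_{\gamma''},\\
\sigma(\vartheta_\gamma)&=\vartheta_{\sigma\gamma},\qquad \sigma\in\GL_2(\Z).
\end{split}
\end{equation}
Here $n_L$ is a common denominator of the scalar products in $L$. The element $\vartheta_{(\lambda,0)}$ is multiplication by a monomial symmetric function, and $\vartheta_{(0,\lambda)}$ is the corresponding Macdonald operator. In a suitable gauge each $\vartheta_\gamma$ is a $q$-difference operator whose coefficients have positive power series expansions. These statements form Theorem \ref{main}.

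A basis of this kind is expected from gauge theory. The algebra $\SH$ describes the line operators of four-dimensional $\mathcal N=2^*$ theory. Kapustin \cite{Ka} labelled line operators by Weyl group orbits of pairs of weights, on which S-duality acts through the modular group, and positivity is part of the framework of Gaiotto, Moore and Neitzke \cite{GMN}. The analogous expectation for cluster varieties is due to Fock and Goncharov \cite{FG}.

In rank one $\SH$ is a skein algebra of the punctured torus. For the closed torus \eqref{intro} follows from the product-to-sum formula of Frohman and Gelca \cite{FrG}. For the punctured torus positivity was conjectured by Thurston \cite{Th} and proved by Bousseau \cite{Bo}, whose scattering diagram is the rank one case of ours. The recent papers \cite{BC} and \cite{GL} treat the algebras of type $A_1$ and $\GL_2$ by mirror symmetry and by wall-crossing. In arbitrary rank, Cautis and Williams \cite{CW} constructed positive bases of $K$-theoretic Coulomb branches from simple objects in a monoidal category. As far as we know, it is open whether their basis is stable under duality, and no basis with both properties \eqref{intro} was known beyond rank one. Our basis is a different one, since it contains orbit sums where theirs contains Weyl characters.

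The starting point is the self-dual Harish-Chandra series, which van Meer and Stokman \cite{vMS} constructed from the bispectral quantum KZ equations (see \cite{vM} and \cite{St} for general root systems). We read this series as an element $\psi$ of a completed quantum torus. Conjugation by $\psi$ carries the realization of $\SH$ in which multiplication operators are diagonal to the one in which Macdonald operators are diagonal. Cutting $\psi$ along a hyperplane gives an intermediate realization. Together with its images under $W$ and $\GL_2(\Z)$, this yields an embedding $\iota_u$ of $\SH$ for each generic point $u$ of $(L\oplus L)\otimes\R$. The key step is Proposition \ref{glue}, which shows that $\iota_u$ does not depend on the choices made.

The embeddings $\iota_u$ jump along rational hyperplanes. We prove that the jumps are positive, and we define $\vartheta_\gamma$ as the basis dual to the functionals ``coefficient of the monomial $\gamma$ at points $u$ near $\gamma$''. This part uses ideas from the theory of scattering diagrams: attractor flows and the support property of Kontsevich and Soibelman \cite{KS}, and the theta functions of Gross, Hacking, Keel and Kontsevich \cite{GHKK} with their description by Mandel \cite{Ma}. The local positivity at a codimension two intersection of walls is a theorem of Davison and Mandel \cite{DM}, recalled in the appendix. We do not need a cluster structure on $\SH$. Root systems with two root lengths are not treated, because the local positivity theorem does not cover them.

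\medskip
\noindent{\bf Conventions}\\
{\bf --} $\K$ is an algebraic closure of $\Q(v,\tau)$, with fixed compatible rational powers of $v$ and $t$.\\
{\bf --} $\Ad(g)f=gfg^{-1}$, and $(z;q)_\infty$ is regarded as a power series in $z$.\\
{\bf --} A very general point of a real vector space is a point outside a suitable countable union of proper algebraic subsets.

\section{The spherical double affine Hecke algebra}

\subsection{The quantum torus}
Let $\mathfrak a=L\otimes\R$, with the invariant scalar product for which roots have square length $2$ (the standard one if $L=\Z^N$). Fix positive roots $R_+$, with half sum $\rho$. Write $Q\supset Q_+$ for the root lattice and its positive cone, $L_+$ for the dominant weights, and $\leq$ for the dominance order. For $\mu\in L_+$ let $m_\mu\in\K[L]^W$ be the orbit sum, $W_\mu$ the stabilizer, and $\mu^*$ the dominant element of $-W\mu$. Set
\[
\Gamma=L\otimes\Z^2,\qquad \Gamma_0=Q\otimes\Z^2,\qquad V=\mathfrak a\otimes\R^2=\mathfrak a\oplus\mathfrak a,
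\]
and give $V$ the symplectic form $\omega((\lambda,\mu),(\lambda',\mu'))=(\mu,\lambda')-(\lambda,\mu')$. For $u=(a,b)\in V$ and $\alpha\in R$ put $\alpha(u)=((\alpha,a),(\alpha,b))\in\R^2$. Then
\begin{equation}\label{det}
\omega(\alpha\otimes\ell,u)=\det(\alpha(u),\ell),\qquad \ell\in\R^2 .
\end{equation}

The quantum torus has the $\K$-basis $Z^\gamma$ ($\gamma\in\Gamma$), with
\[
Z^\gamma Z^{\gamma'}=v^{\omega(\gamma,\gamma')}Z^{\gamma+\gamma'}.
\]
Put $x^\lambda=Z^{(\lambda,0)}$ and $y^\mu=Z^{(0,\mu)}$. Thus $y^\mu$ is the shift operator $x^\lambda\mapsto q^{(\lambda,\mu)}x^\lambda$, and $Z^{(\lambda,\mu)}=v^{(\lambda,\mu)}x^\lambda y^\mu$. For $f=\sum f_\lambda e^\lambda\in\K[L]$ and $\ell\in\Z^2$ we write $f[\ell]=\sum f_\lambda Z^{\lambda\otimes\ell}$.

The groups $W$ and $\GL_2(\Z)$ permute the $Z^\gamma$. Matrices of determinant $-1$ act by anti-automorphisms, all other elements by automorphisms. We will use
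\[
\sn(\lambda,\mu)=(\lambda+\mu,\mu),\qquad \sw(\lambda,\mu)=(\mu,\lambda),\qquad \sr(\lambda,\mu)=(\lambda,-\mu).
\]
The first two generate $\GL_2(\Z)$.

A monoid $M\subset\Gamma_0$ is called pointed if some linear function, called a degree, is bounded below on $M$ by a positive multiple of the norm. The formal sums $\sum f_\gamma Z^\gamma$ supported on $\Sigma-M$ for some finite set $\Sigma$ then form a ring $\mathcal T_M$. The sums $1+\sum_{\gamma\in M\setminus0}g_\gamma Z^{-\gamma}$ form a group $G_M$, and we call the $\gamma\neq0$ with $g_\gamma\neq0$ the charges of such a sum. If two formal sums lie in both $\mathcal T_M$ and $\mathcal T_{M'}$, then their product is the same formal sum in both rings. We use this without further comment.

Let $\phi_j$ be the endomorphism of $\Q(v)[\tau^{\pm1}]$ with $\phi_j(-v)=(-v)^j$ and $\phi_j(\tau)=\tau^j$, and set
\[
\E(pz)=\exp\Bigl(\sum_{j\geq1}\phi_j\Bigl(\frac{vp}{1-v^2}\Bigr)\frac{z^j}{j}\Bigr),\qquad p\in\Q(v)[\tau^{\pm1}].
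\]
This takes sums in $p$ to products, and
\begin{equation}\label{Eexpl}
\E(v^n\tau^mz)=\begin{cases}\prod_{k\geq0}(1+v^{n+2k+1}\tau^mz),& n\text{ even},\\ \prod_{k\geq0}(1-v^{n+2k+1}\tau^mz)^{-1},& n\text{ odd}.\end{cases}
\end{equation}
Every series in $1+z\,\Q(v)[\tau^{\pm1}][[z]]$ is uniquely of the form $\prod_{k\geq1}\E(p_kz^k)$. The basic example is
\begin{equation}\label{B}
B(z)=\E\bigl((\tau+\tau^{-1}+v+v^{-1})z\bigr)=\frac{(tz;q)_\infty(qz/t;q)_\infty}{(z;q)_\infty(qz;q)_\infty}.
\end{equation}
For a subset $S$ of a positive system and a primitive $\ell\in\Z^2$ put
\[
B_{S,\ell}=\prod_{\alpha\in S}B(Z^{-\alpha\otimes\ell}),\qquad B_1=B_{R_+,(1,0)}.
\]

\subsection{Macdonald operators}
Let $\HH\subset\K(x)\#\widehat W$ be the double affine Hecke algebra in its basic representation on $\K[x]=\K[L]$, where $\widehat W=W\ltimes L$. Let $H_0$ be the finite Hecke algebra and $\ee\in H_0$ the symmetrizer. The spherical algebra $\SH=\ee\HH\ee$ is faithfully realized by $W$-invariant difference operators $\sum_\nu a_\nu(x)y^\nu$ with rational coefficients. We use the following standard facts (see \cite[Chpt. 1 and 3]{C} and \cite[Chpt. 4 and 5]{M}).
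\begin{itemize}
\item[{\bf (H1)}] The $T_w$ ($w\in\widehat W$) form a $\K[x]$-basis of $\HH$. Each $T_w$ is a $\K(x)$-linear combination of the $w'\leq w$ in the Bruhat order, in which $w$ occurs. We have $\HH=\K[x]H_0\K[Y]$ and $\K[x]H_0=H_0\K[x]$. The idempotent $\ee$ commutes with $\K[x]^W$ and $\K[Y]^W$, and equals $\sum_{w\in W}w\,c(x)$ for some $c\in\K(x)$.
\item[{\bf (H2)}] For $w\in\widehat W$ the algebra $\HH$ contains an intertwiner $d_w(x)w$. Up to a monomial, $d_w$ is a product of factors $x^a-t^{\pm1}$, where the $a$ are affine roots whose hyperplanes separate the fundamental alcove from its image under $w$. Here $x^{\alpha+n}=q^nx^\alpha$.
\item[{\bf (H3)}] The subalgebra $A_Y=\K[Y]^W\ee$ is spanned by the Macdonald operators $\mathsf D_\mu$ ($\mu\in L_+$), with eigenvalues $m_\mu(q^\lambda t^\rho)$. The shifts $y^\nu$ in $\mathsf D_\mu$ satisfy $\nu\leq\mu$, and the coefficient of $y^\mu$ is
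\[
a_\mu=\prod_{\alpha\in R_+}\prod_{j=0}^{(\mu,\alpha)-1}t^{-1/2}\frac{1-tq^jx^\alpha}{1-q^jx^\alpha}.
\]
The formal adjoint is $\sr(\mathsf D_\mu)=\Delta\mathsf D_{\mu^*}\Delta^{-1}$, with the weight function $\Delta=\prod_{\alpha\in R}(x^\alpha;q)_\infty/(tx^\alpha;q)_\infty$.
\item[{\bf (H4)}] The duality anti-involution of $\SH$ exchanges $A_Y$ and $A_x=\K[x]^W\ee$. Conjugation by the Gaussian, which acts on difference operators as $\sn$, preserves $\SH$.
\end{itemize}

The next result is proved by adapting an argument of Levasseur and Stafford \cite{LS}, used for rational Cherednik algebras in \cite{BEG}.

\begin{prop}\label{gen}
The algebra $\SH$ is simple, and it is generated by $A_x$ and $A_Y$.
\end{prop}
\begin{proof}
Let $I$ be a nonzero ideal of $\HH$, and take $0\neq h\in I$ with the fewest terms in $\K(x)\#\widehat W$. After multiplying by an intertwiner, the identity of $\widehat W$ occurs in $h$. The commutators $[x^\lambda,h]$ have fewer terms, so they vanish. Hence $h\in I\cap\K[x]$, and the zero set $\mathcal Z$ of $I\cap\K[x]$ is a proper closed subset of the torus.

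Suppose that $\xi\in\mathcal Z$, and consider the affine roots $a$ with $x^a(\xi)=t$. If an integral combination of them is a constant $n$, then $q^n$ is a power of $t$, so $n=0$. Their hyperplanes therefore have a common point, and the component $O$ of their complement which contains the fundamental alcove is a translate of an open cone. For $f\in I\cap\K[x]$ the product $d_ww\cdot f\cdot d_{w^{-1}}w^{-1}$ lies in $I\cap\K[x]$. By (H2) this shows that $w^{-1}\xi\in\mathcal Z$ whenever $w$ maps the fundamental alcove into $O$. So $q^\nu\xi\in\mathcal Z$ for all $\nu\in L$ in an open cone. These points are Zariski dense, a contradiction. Thus $\mathcal Z$ is empty and $I=\HH$. It follows that $\HH$ and $\ee\HH\ee$ are simple.

Let $\SH'$ be the subalgebra generated by $A_x$ and $A_Y$, and let $F=\K(x)^W$. The $W$-invariant difference operators with shifts in $W\mu$ form a space $\mathcal D_\mu\simeq\K(x)^{W_\mu}$. The algebra $F\otimes A_x$ acts on it by left and right multiplication, through the map $f\otimes f'\mapsto f(x)f'(q^\mu x)$. By Galois theory this map is onto $\K(x)^{W_\mu}$, and its kernel determines $\mu\in L_+$. The $\mathcal D_\mu$ are thus pairwise nonisomorphic simple modules, and $F\,\mathsf D_\mu A_x\supset\mathcal D_\mu$. Consequently every $h\in\SH$ satisfies $dh\in\SH'$ for some $0\neq d\in A_x$.

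By (H1), $\SH=\sum_jA_xh_jA_Y$ for finitely many $h_j$. Hence $d\,\SH\subset\SH'$ for a single $0\neq d\in A_x$. By (H4) also $\SH d'\subset\SH'$ for some $d'\neq0$. Since $\SH$ is a domain, $\SH d'd\,\SH$ is a nonzero ideal contained in $\SH'$. Therefore $\SH'=\SH$.
\end{proof}

We now change the gauge. Put
\[
G(x)=\prod_{\alpha\in R_+}\frac{(qx^{-\alpha};q)_\infty}{(qx^{-\alpha}/t;q)_\infty},
\]
apply the automorphism $y^\nu\mapsto t^{-(\nu,\rho)}G^{-1}y^\nu G$ to $\SH$, and expand all coefficients in the $x^{-\alpha}$ ($\alpha\in R_+$). We call the resulting algebra of formal sums $\cS$, and we write $D_\mu\in\cS$ for the image of $\mathsf D_\mu$. The coefficient of $y^\mu$ in $D_\mu$ is $1$. The set of shifts occurring in an element of $\cS$ is finite and $W$-stable. Moreover
\begin{equation}\label{nr}
\sn\cS=\cS,\qquad \sr(D_\mu)=B_1^{-1}D_{\mu^*}B_1 .
\end{equation}
For the second formula write $t=q^\kappa$ and $\theta(z)=(z;q)_\infty(q/z;q)_\infty$. Then
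\[
x^{-2\kappa\rho}G^2\Delta B_1=\prod_{\alpha\in R_+}x^{-\kappa\alpha}\theta(x^\alpha)/\theta(tx^\alpha)
\]
is invariant under all shifts, so the formula follows from (H3).

\begin{lem}\label{lead}
For $\mu\in L_+$ and $f\in\K[x]^{W_\mu}$ there is an element of $\cS$ of the form $f(x)y^\mu+\sum_{\nu<\mu}f_\nu(x)y^\nu$.
\end{lem}
\begin{proof}
The double cosets $Wy^\nu W$ with $\nu\in L_+$, $\nu\leq\mu$, form a lower set for the Bruhat order. By (H1), the elements of $\HH$ supported on this set are the $\K[x]$-combinations of the corresponding $T_w$. Let $w_\mu$ be the shortest element of $Wy^\mu W$. Modulo smaller double cosets, every element of $\SH$ with shifts $\leq\mu$ then equals $\ee f_0T_{w_\mu}\ee$ for some $f_0\in\K[x]$. On $W$-invariant functions $T_{w_\mu}$ involves just one shift $\mu'\in W\mu$, say with coefficient $a(x)$. The coefficient of $y^{\mu'}$ in $\ee f_0T_{w_\mu}\ee$ is $\sum_{w\in W_{\mu'}}w(cf_0a)$, which is $\K[x]^{W_{\mu'}}$-linear in $f_0$. By $W$-invariance, the coefficients of $y^\mu$ in elements with shifts $\leq\mu$ form a $\K[x]^{W_\mu}$-module. It contains $a_\mu$, hence $fa_\mu$.
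\end{proof}

\subsection{The Harish-Chandra series}
We need the following theorem of van Meer and Stokman \cite[\S6.3]{vMS} for $\GL_N$, and of van Meer \cite{vM} for weight lattices (see also \cite[\S3]{St}).

\begin{thm}\label{HC}
There is a series $\psi=1+\sum_{\beta,\beta'\in Q_+\setminus0}\psi_{\beta,\beta'}\,x^{-\beta}y^{-\beta'}$ such that
\[
D_\mu\psi=\psi\, m_\mu(y)\quad(\mu\in L_+),\qquad \sw(\psi)=\psi .
\]
\end{thm}

In the notation of \cite{vMS} we have $t=k^{-2}$ and $y=w_0\gamma$. Up to a constant, $\psi$ is the power series part $\Psi^+$ of the basic Harish-Chandra series divided by $G(x)G(y)$. The identity $\sw(\psi)=\psi$ is its self-duality, combined with the symmetry under the diagram automorphism $-w_0$.

Applying $\sw$ to the eigenvalue equation gives $\psi^{-1}m_\mu(x)\psi=\sw(D_\mu)$. Proposition \ref{gen} and \eqref{nr} now imply
\begin{equation}\label{conj}
\psi^{-1}\cS\psi=\sw\cS,\qquad B_1^{-1}\cS B_1=\sr\cS .
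\end{equation}

\section{Factorization of the Harish-Chandra series}

\subsection{Ordered products}
An arc is a connected set of rays in $\R^2$ whose closure lies in an open half-plane. Arcs are ordered counterclockwise and written as intervals. Primitive vectors of $\Z^2$ are identified with the rays they span. For an arc $J$ and a subset $S$ of a positive system, the $\alpha\otimes\ell$ with $\alpha\in S$ and $\ell\in J$ primitive generate a pointed monoid $M(S,J)$. We define
\[
\Theta_{S,J}=\prod_{\ell\in J}B_{S,\ell}\in G_{M(S,J)},
\]
with later rays to the left. Only finitely many factors contribute to each coefficient. We have $\sigma\Theta_{S,J}=\Theta_{S,\sigma J}$ for all $\sigma\in\GL_2(\Z)$, and $\Theta_{-S,-J}=\Theta_{S,J}$.

The recursion \eqref{farey} below serves as a tool. It is closely related to Cherednik's \cite{CM} difference Macdonald-Mehta identity, and to the formula of \cite{LNS} for the Gaussian in the Macdonald operators.

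\begin{prop}\label{prod}
We have $\psi^{-1}=\Theta_{R_+,J}$, where $J$ is the open arc from $(1,0)$ to $(0,1)$.
\end{prop}
\begin{proof}
Put $\sn'=\sw\sn\sw$ and $B_2=B_{R_+,(1,1)}=\sn\sw(B_1)$. We claim that
\begin{equation}\label{farey}
\psi=\sn(\psi)\,B_2^{-1}\,\sn'(\psi).
\end{equation}
Denote the right side by $\psi'$. From \eqref{nr}, \eqref{conj} and the matrix identity $\sn\sw\sr=\sn'\sn^{-1}$ we get
\[
\begin{split}
\sn(\psi)^{-1}\,\cS\,\sn(\psi)&=\sn\sw\cS,\\
B_2(\sn\sw\cS)B_2^{-1}&=\sn\sw\sr\cS=\sn'\cS,\\
\sn'(\psi)^{-1}(\sn'\cS)\,\sn'(\psi)&=\sn'\sw\cS=\sw\cS .
\end{split}
\]
Hence $\chi=\psi^{-1}\psi'$ normalizes $\sw\cS$. All exponents of $x$ in $\chi-1$ lie in $-Q_+\setminus0$, and so do those in $\chi m_\mu(y)\chi^{-1}-m_\mu(y)\in\sw\cS$. But the exponents of $x$ in an element of $\sw\cS$ form a $W$-stable set. Thus $\chi$ commutes with all $m_\mu(y)$. This forces $\chi$ to be independent of $x$, so $\chi=1$.

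Iterating \eqref{farey} $j$ times writes $\psi$ as the ordered product of the $B_{R_+,\ell}^{-1}$ with $\ell$ in the first $j$ levels of the Stern-Brocot tree, interlaced with series $\sigma(\psi)$, where $\sigma$ is a word of length $j$ in $\sn$ and $\sn'$. These series tend to $1$ as $j\to\infty$.
\end{proof}

\subsection{Transport around a half circle}
An invariant function placed on the line through $\ell$ can be transported to another ray from either end of the line. The two results agree.

\begin{lem}\label{routes}
Let $S$ be a positive system and $f\in\K[L]^W$, or let $S=\{\alpha\}$ and $f\in\K[L]^{s_\alpha}$. Let $\ell$ be primitive and let $\xi$ be a ray strictly between $\ell$ and $-\ell$. Then, as formal sums,
\[
\Ad(\Theta_{S,(\ell,\xi)})f[\ell]=\Ad(\Theta_{S,[\xi,-\ell)}^{-1})f[\ell].
\]
\end{lem}
\begin{proof}
In the first case we may assume $S=R_+$, $\ell=(0,-1)$ and $f[\ell]=m_\mu(y)$. Moving $\xi$ conjugates both sides by the same ordered product, so we may also assume $\xi=(1,0)$. By Proposition \ref{prod} and \eqref{nr}, the left side is
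\[
\Ad(\sr(\psi)^{-1})m_\mu(y)=\sr(D_{\mu^*})=B_1^{-1}D_\mu B_1 .
\]
The right side is $\Ad(B_1^{-1}\psi)m_\mu(y)$, which is the same.

In the second case decompose each weight as $\lambda^\perp+j\alpha/2$ with $\lambda^\perp$ orthogonal to $\alpha$. The monomials $Z^{\lambda^\perp\otimes\ell}$ commute with all $Z^{\alpha\otimes k}$. The statement therefore reduces to the first case for the root system $A_1$.
\end{proof}

\section{The charts}

\subsection{Cells}
Let $V^\circ$ be the set of $u\in V$ with $\alpha(u)\neq0$ for all roots $\alpha$. For $u\in V$ put
\[
\Lambda(u)=\{\gamma\in\Gamma_0\mid\omega(\gamma,u)=0\},
\]
and for $0\neq\gamma\in\Gamma_0$ let $\gamma^\perp$ be the hyperplane $\omega(\gamma,\cdot)=0$.

\begin{defi}
A point $u\in V^\circ$ is general if $\alpha(u)$ and $\beta(u)$ are linearly independent for $\beta\neq\pm\alpha$, and no $\alpha(u)$ has a quadratic irrational slope. A general point $u$ is generic if $\Lambda(u)=0$, and $\gamma$-generic if $\Lambda(u)=\Q\gamma\cap\Gamma_0$.
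\end{defi}

Very general points of $V$ are generic. Very general points of $\gamma^\perp$ are $\gamma$-generic, since the irreducible quadrics $\det(\alpha(u),\beta(u))=0$ contain no hyperplane.

A cell for $u\in V^\circ$ is a pair $(S,J)$ of a positive system and an arc such that $\alpha(u)$ spans a ray of $J$ for all $\alpha\in S$. Each open half-plane whose boundary avoids the $\alpha(u)$ contains such an arc, which can be chosen to work for all points near $u$. By Lemma \ref{birk} there is a unique factorization
\begin{equation}\label{fact}
\Theta_{S,J}=g_+g_0g_- ,
\end{equation}
where the charges $\gamma$ of $g_+$, $g_0$, $g_-$ have $\omega(\gamma,u)$ positive, zero and negative, respectively. We write $G_+,G_0,G_-$ for the corresponding groups.

For $f\in\K[L]^W$ and a primitive $\ell\in J$ put
\begin{equation}\label{fl}
f^\ell_u=\Ad\bigl(g_-\Theta_{S,J_{<\ell}}^{-1}\bigr)f[\ell],
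\end{equation}
where $J_{<\ell}$ is the part of $J$ before $\ell$. If instead $-\ell\in J$, we put $f^\ell_u=\check f^{-\ell}_u$, where $\check f$ is the function with $\check f[-\ell]=f[\ell]$.

\begin{prop}\label{glue}
Let $u$ be general.\\
{\bf (i)} The factor $g_0$ does not depend on the cell. We denote it by $g(u)$.\\
{\bf (ii)} If $u$ is generic, the formal sum $f^\ell_u$ is the same for all cells whose arc contains $\ell$ or $-\ell$.
\end{prop}
\begin{proof}
We treat both parts together; for (i) ignore $\ell$. Enlarging $J$ multiplies $\Theta_{S,J}$ by an element of $G_+$ on the left and by an element of $G_-$ on the right, by \eqref{det}. This changes neither $g_0$ nor $f_u^\ell$. Both therefore depend only on an open half-plane $H$ containing $J$, and they stay the same when $H$ rotates without its boundary meeting $\R\ell$ or one of the lines $\R\alpha(u)$. The half-planes $H$ and $-H$ give the same result. Any two positions of the boundary can be joined without crossing $\R\ell$. So it suffices to consider the crossing of a single line $\R\alpha(u)$.

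Let $\xi$ be the ray of $\alpha(u)$, and suppose that $\xi$ leaves $H$ and $-\xi$ enters. The two positive systems are $S'\cup\{\alpha\}$ and $S'\cup\{-\alpha\}$ for some $S'$. Hence $\alpha$ is simple in the first one, and $s_\alpha S'=S'$. Choose an arc $J_0=[\xi_1,\xi_2]$ strictly between $\xi$ and $-\xi$ which contains $\ell$ and all $\beta(u)$ with $\beta\in S'$. We compare the cells
\[
(S'\cup\{\alpha\},[\xi,\xi_2])\qquad\text{and}\qquad(S'\cup\{-\alpha\},[\xi_1,-\xi]).
\]
Denote their ordered products by $\Theta,\Theta'$ and their monoids by $M,M'$.

Write $A_J=\Theta_{\{\alpha\},J}$ and $F_k=B_{S',k}$, and put $b=A_{\{\xi\}}\in G_0$. For primitive $k$ strictly between $\xi$ and $-\xi$ we define
\begin{equation}\label{hat}
\widehat F_k=\Ad(A_{[\xi,k)}^{-1})F_k=\Ad(A_{(-k,\xi)})F_k .
\end{equation}
The two expressions agree by Lemma \ref{routes}. Indeed, if we grade $F_k$ by the total coefficient of the simple roots other than $\alpha$, each component is an $s_\alpha$-invariant Laurent polynomial. In the same way $f[\ell]$ gives a formal sum $\widehat f$ with two expressions. We write $\widehat F_I$ for the ordered product of the $\widehat F_k$ over an arc $I$, with $\widehat F_{\pm\xi}=F_{\pm\xi}$ if $\xi$ is rational.

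By \eqref{det}, the charges of $F_k$ are negative at $u$ for $k$ before $J_0$, and positive for $k$ after $J_0$. The charges of $A_{(-k,\xi)}$ are negative and those of $A_{[\xi,k)}$ are nonnegative. Using the appropriate expression in \eqref{hat}, we find
\[
\widehat F_{[\xi,\xi_1)}\in G_-,\qquad \widehat F_{(\xi_2,-\xi]}\in G_+ .
\]
Now move the factors belonging to $\alpha$ to the left in $\Theta$. In $\Theta'$ move those belonging to $-\alpha$ to the right, except for the last one, which is $b$. The result is
\[
\begin{split}
\Theta&=A_{(\xi,\xi_2]}\cdot b\widehat F_{J_0}\cdot\widehat F_{[\xi,\xi_1)},\\
\Theta'&=\Ad(b)\bigl(\widehat F_{(\xi_2,-\xi]}\bigr)\cdot b\widehat F_{J_0}\cdot A_{[-\xi_1,\xi)} .
\end{split}
\]
In both lines the first factor is in $G_+$ and the last is in $G_-$. The middle factor lies in $G_{M\cap M'}$ by \eqref{hat}, so its factorization $b\widehat F_{J_0}=h_+h_0h_-$ is the same in both cells. Hence $g_0=h_0$ in both cells, which proves (i).

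The factor $g_-$ equals $h_-\widehat F_{[\xi,\xi_1)}$ in the first cell and $h_-A_{[-\xi_1,\xi)}$ in the second. The parts of $\Theta$ and $\Theta'$ before $\ell$ are
\[
A_{[\xi,\ell)}\,\widehat F_{[\xi_1,\ell)}\,\widehat F_{[\xi,\xi_1)}\qquad\text{and}\qquad A_{[-\ell,\xi)}^{-1}\,\widehat F_{[\xi_1,\ell)}\,A_{[-\xi_1,\xi)} .
\]
So in both cells \eqref{fl} equals $\Ad\bigl(h_-\widehat F_{[\xi_1,\ell)}^{-1}\bigr)\widehat f$, which proves (ii).
\end{proof}

\subsection{The embeddings}
Let $u$ be generic. Choose a cell $(wR_+,J)$ for $u$ with $(1,0)\in J$, and define an injective algebra homomorphism
\begin{equation}\label{iota}
\iota_u=\Ad\bigl(g_-\Theta_{wR_+,J_{\leq(1,0)}}^{-1}\bigr)\circ w\colon\ \cS\longrightarrow\mathcal T_{M(wR_+,J)} .
\end{equation}
We call $\iota_u$ the chart at $u$, and we write $\iota_u(f)=\sum_\gamma f_\gamma(u)Z^\gamma$.

\begin{prop}\label{charts}
{\bf (i)} We have $\iota_u(m_\mu(x))=(m_\mu)_u^{(1,0)}$ and $\iota_u(D_\mu)=(m_\mu)_u^{(0,1)}$. In particular $\iota_u$ does not depend on the cell, and $\iota_{wu}=w\circ\iota_u$ for $w\in W$.\\
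{\bf (ii)} There is an action of $\GL_2(\Z)$ on $\cS$ such that $\iota_{\sigma u}(\sigma\cdot f)=\sigma\iota_u(f)$. The element $\sn$ acts by conjugation with the Gaussian, and $\sw$ acts by the duality anti-involution, which exchanges $m_\mu(x)$ and $D_\mu$.
\end{prop}
\begin{proof}
(i) The first formula is clear. For the second, enlarge $J$ so that it contains $(0,1)$ or $(0,-1)$. In the first case apply Proposition \ref{prod}. In the second case apply the identity $\Ad(B_1\Theta_{R_+,((0,-1),(1,0))})m_\mu(y)=D_\mu$ from the proof of Lemma \ref{routes}. The remaining statements follow from Propositions \ref{gen} and \ref{glue}.

(ii) Since $\sn$ fixes $(1,0)$, formula \eqref{iota} gives $\iota_{\sn u}\circ\sn=\sn\circ\iota_u$. The map $\sw$ reverses products, the order of rays and the sign of $\omega$. So the negative factor of $\Theta_{S,\sw J}$ at $\sw u$ is $\sw(g_+)$. Since $g_-\Theta_{S,J_{<\ell}}^{-1}=g_+^{-1}\Theta_{S,J_{\geq\ell}}$, it follows that $\sw(f_u^\ell)=f^{\sw\ell}_{\sw u}$. By (i), $\sw$ thus corresponds to the anti-involution $f\mapsto\sw(\psi^{-1}f\psi)$ of $\cS$, which exchanges $m_\mu(x)$ and $D_\mu$. The charts are injective, so all relations between $\sn$ and $\sw$ hold on $\cS$.
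\end{proof}

By Lemma \ref{birk}, applied in a fixed cell, each coefficient $f_\gamma(u)$ is constant near a generic point. Near an arbitrary point of $V^\circ$ it depends only on the signs of finitely many $\omega(\gamma',u)$. Let $u$ be $\gamma'$-generic, where $\gamma'$ is primitive and its sign is chosen so that $g(u)$ is a series in $Z^{-\gamma'}$. For generic points $u_\pm$ with $\pm\omega(\gamma',u_\pm)>0$, the same lemma gives the wall-crossing formula
\begin{equation}\label{cross}
\iota_{u_-}(f)=\Ad(g(u))\,\iota_{u_+}(f).
\end{equation}
It holds in any prescribed finite set of coefficients once $u_\pm$ are close enough to $u$.

\subsection{Support estimates}
Let $h_1,h_2$ be the linear functions $z\mapsto z_1\pm\sqrt2z_2$ on $\R^2$, and consider the convex function
\[
\varphi(u)=\sum_{i=1,2}\ \sum_{\alpha\in R_+}|h_i(\alpha(u))|,\qquad u\in V .
\]
Call $u$ noncritical if all $h_i(\alpha(u))$ are nonzero; general points are noncritical. At such a point let $d_u$ be the differential of $\varphi$. Only finitely many linear functions $d_u$ occur. By convexity,
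\begin{equation}\label{mono}
s\mapsto d_{u+s\gamma}(\gamma)\ \text{ is nondecreasing},
\end{equation}
and it equals $\pm\varphi(\gamma)$ for $\pm s$ large.

\begin{lem}\label{supp}
There is a constant $c>0$, and for each $f\in\cS$ a constant $C_f$, with the following properties.\\
{\bf (i)} If $u$ is general and $\gamma$ is a charge of $g(u)$, then $d_u(\gamma)\geq c|\gamma|$.\\
{\bf (ii)} If $u$ is generic and $f_\gamma(u)\neq0$, then $d_u(\gamma)\leq C_f-c|\gamma|$.
\end{lem}
\begin{proof}
Choose cells $(S_i,J_i)$ for $u$ with $J_i$ in the half-plane $h_i>0$. Then
\[
d_u(\gamma)=\sum_{i=1,2}(2\rho_i,h_i(\gamma)),
\]
where $\rho_i$ is the half sum of $S_i$ and $h_i(\gamma)\in\mathfrak a$ is the contraction of $\gamma$ with $h_i$. For $\gamma\in M(S_i,J_i)$ the vector $h_i(\gamma)$ is a nonnegative combination of roots in $S_i$. Hence $(2\rho_i,h_i(\gamma))$ is at least a fixed positive multiple of $|h_i(\gamma)|$. By Proposition \ref{glue} the charges of $g(u)$ lie in both monoids. Since $h_1$ and $h_2$ are independent, (i) follows.

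For (ii) take $J_i$ to contain one of $\pm(1,0)$ and one of $\pm(0,1)$. Write $f$ as a polynomial in the $m_\mu(x)$ and $D_\mu$. By \eqref{fl} and Proposition \ref{charts}(i), the support of $\iota_u(f)$ lies in $\Sigma-M(S_i,J_i)$ for both $i$, with a finite set $\Sigma$ that does not depend on $u$. Now argue as before.
\end{proof}

\section{Positivity of the walls}

Put $\cP_0=\Z_{\geq0}[v^{\pm1},\tau^{\pm1}]$. At a $\gamma$-generic point $u$ we can write uniquely
\[
g(u)=\prod_{\gamma'\in\Lambda(u)\setminus0}\E\bigl(p_{\gamma'}(u)Z^{-\gamma'}\bigr),
\]
where the nonzero $p_{\gamma'}(u)$ belong to one of the two rays of $\Lambda(u)$. By Lemma \ref{supp}(i),
\begin{equation}\label{psupp}
p_\gamma(u)\neq0\ \Longrightarrow\ d_u(\gamma)\geq c|\gamma| .
\end{equation}

\begin{thm}\label{walls}
For $0\neq\gamma\in\Gamma_0$ and every $\gamma$-generic point $u$ we have $p_\gamma(u)\in\cP_0$.
\end{thm}
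\begin{proof}
By \eqref{psupp}, the values $d_u(\gamma)$ with $p_\gamma(u)\neq0$ form a discrete set of positive numbers. We use induction on this value.

Suppose first that $\gamma\in\alpha\otimes\Z^2$ for a root $\alpha$. Then $\alpha(u)$ spans a rational ray $\ell$. As in the proof of Proposition \ref{glue}, choose a cell $(S,J)$ in which $\alpha$ is simple. Discarding all charges that involve other simple roots is a homomorphism compatible with \eqref{fact}. It sends $\Theta_{S,J}$ to $\Theta_{\{\alpha\},J}$ and fixes $g(u)$. Hence $g(u)=B(Z^{-\alpha\otimes\ell})$, and \eqref{B} gives the claim.

Now suppose that $\gamma$ lies in no $\alpha\otimes\Z^2$. By Lemma \ref{birk}, $p_\gamma$ is constant near $u$ in $\gamma^\perp$, so we may take $u$ very general in $\gamma^\perp$. Consider the points $u_s=u-s\gamma$ for $s\geq0$. All but countably many of them are $\gamma$-generic. An element of $\Lambda(u_s)$ which is $\omega$-orthogonal to $\gamma$ lies in $\Lambda(u)$, so it is proportional to $\gamma$. Hence $\Lambda(u_s)$ has rank at most two, and if the rank is two then $\omega$ is nondegenerate on it. In particular $u_s\in V^\circ$, since $\alpha(u_s)=0$ would give $\Lambda(u_s)\supset\alpha\otimes\Z^2+\Z\gamma$.

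For large $s$ we have $d_{u_s}(\gamma)=-\varphi(\gamma)<0$, so $p_\gamma(u_s)=0$. By Lemma \ref{birk} and compactness, $p_\gamma(u_s)$ has finitely many jumps, all at points where $\Lambda(u_s)$ has rank two. It suffices to show that at each such point $u_*$,
\begin{equation}\label{jump}
p_\gamma(u_*+\delta\gamma)-p_\gamma(u_*-\delta\gamma)\in\cP_0\qquad(\delta>0\text{ small}).
\end{equation}

Put $\Lambda=\Lambda(u_*)$. The point $u_*$ is the projection of $u$ along $\gamma$ onto $\Lambda^\perp$, so it is very general in $\Lambda^\perp$. This subspace does not lie in a hyperplane $h_i(\alpha(\cdot))=0$. Otherwise the rational plane $\Lambda\otimes\R$ would contain $\alpha\otimes\xi$ for an irrational direction $\xi$, hence would equal $\alpha\otimes\R^2$, which does not contain $\gamma$. So $u_*$ is noncritical. We write $d=d_{u_*}$; by \eqref{mono}, $d(\gamma)\leq d_u(\gamma)$.

Take a cell that works for all points near $u_*$, and let $g_0$ be the middle factor at $u_*$. Its charges lie in a pointed submonoid of $\Lambda$, whose rays are totally ordered by $\omega$. Factor $g_0$ over these rays in both orders,
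\[
g_0=\prod\E(p^{\mathrm{in}}_{\gamma'}Z^{-\gamma'})=\prod\E(p^{\mathrm{out}}_{\gamma'}Z^{-\gamma'}).
\]
In the first product $\gamma''$ stands to the left of $\gamma'$ if $\omega(\gamma',\gamma'')>0$, and in the second product to the right. By Lemma \ref{birk}, $p^{\mathrm{in}}_{\gamma'}$ is the value of $p_{\gamma'}$ at $\gamma'$-generic points near $u_*-\delta\gamma'$, and $p^{\mathrm{out}}_{\gamma'}$ is its value near $u_*+\delta\gamma'$, for small $\delta>0$. So all nontrivial factors satisfy $d(\gamma')\geq c|\gamma'|$, and by induction $p^{\mathrm{in}}_{\gamma'}\in\cP_0$ whenever $d(\gamma')<d(\gamma)$.

Work modulo monomials $Z^{-\gamma'}$ with $d(\gamma')>d(\gamma)$. The factors with $d(\gamma')=d(\gamma)$ are then central. Thus $p_\gamma^{\mathrm{out}}-p_\gamma^{\mathrm{in}}$ is the exponent of $\gamma$ obtained by reordering the finitely many incoming factors with $d(\gamma')<d(\gamma)$. It lies in $\cP_0$ by Theorem \ref{DM}. This proves \eqref{jump}.
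\end{proof}

\section{The basis}

\subsection{The coefficient functionals}
\begin{lem}\label{cdef}
Let $f\in\cS$ and $\gamma\in\Gamma$. The coefficient $f_\gamma(u)$ is constant on the generic points of an open convex cone containing $\gamma$. Its value $c_\gamma(f)$ on this cone vanishes for all but finitely many $\gamma$, and
\[
c_{w\gamma}(f)=c_\gamma(f),\qquad c_{\sigma\gamma}(\sigma\cdot f)=c_\gamma(f)\qquad(w\in W,\ \sigma\in\GL_2(\Z)).
\]
\end{lem}
\begin{proof}
Consider a crossing \eqref{cross} with $g(u)\neq1$, so that $d_u(\gamma')>0$. It changes $f_\gamma$ by a linear combination of the $f_{\gamma+k\gamma'}$ with $k\geq1$, and it does not change $f_\gamma$ at all if $\omega(\gamma',\gamma)=0$. If $f_{\gamma+k\gamma'}\neq0$ near $u$, then Lemma \ref{supp}(ii) gives
\[
c|\gamma+k\gamma'|\leq C_f-d_u(\gamma).
\]
The right side is bounded independently of $u$. So $f_\gamma$ can change only across finitely many hyperplanes, none of which contains $\gamma$.

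Let $O$ be the component of their complement that contains $\gamma$. After a small perturbation, two generic points of $O$ are joined by a segment which meets each hyperplane $\gamma'^\perp$ only in $\gamma'$-generic points. Such a segment lies in $V^\circ$, and $f_\gamma$ is constant along it. This proves the first statement.

For $u$ near $\gamma$ we have $d_u(\gamma)=\varphi(\gamma)\geq0$, so $c_\gamma(f)\neq0$ implies $c|\gamma|\leq C_f$. The symmetries follow from Proposition \ref{charts}.
\end{proof}

\begin{lem}\label{rec}
Let $f\in\cS$, $\gamma\in\Gamma$, and let $u$ be generic. Then
\begin{equation}\label{recursion}
f_\gamma(u)=c_\gamma(f)+\sum_jn_j\,f_{\gamma_j}(u_j)
\end{equation}
for finitely many generic points $u_j$, elements $\gamma_j\in\Gamma$ with $d_{u_j}(\gamma_j)>d_u(\gamma)$, and $n_j\in\cP_0$.
\end{lem}
\begin{proof}
We may assume that $u$ is very general. Then the half-line $u+s\gamma$ ($s\geq0$) meets each hyperplane $\gamma'^\perp$ at most once, transversally and in a $\gamma'$-generic point. For large $s$ the coefficient $f_\gamma(u+s\gamma)$ equals $c_\gamma(f)$, and it has finitely many jumps.

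Consider a jump at $u_*\in\gamma'^\perp$, with $\gamma'$ as in \eqref{cross}, and let $\epsilon=\pm1$ be the sign of $\omega(\gamma',\gamma)$. Formula \eqref{cross} reads
\[
\iota_{u_*-\delta\gamma}(f)=\Ad(g(u_*)^\epsilon)\,\iota_{u_*+\delta\gamma}(f).
\]
Hence
\[
f_\gamma(u_*-\delta\gamma)=f_\gamma(u_*+\delta\gamma)+\sum_{k\geq1}n_k\,f_{\gamma+k\gamma'}(u_*+\delta\gamma),
\]
where the sum is finite and $n_k$ is the coefficient of $Z^\gamma$ in $\Ad(g(u_*)^\epsilon)Z^{\gamma+k\gamma'}$. By Theorem \ref{walls} and Lemma \ref{adpos}, $n_k\in\cP_0$. Finally $d_{u_*}(\gamma+k\gamma')>d_{u_*}(\gamma)\geq d_u(\gamma)$, by Lemma \ref{supp}(i) and \eqref{mono}.
\end{proof}

By Lemma \ref{supp}(ii), the values $d_u(\gamma)$ with $f_\gamma(u)\neq0$ form a discrete set that is bounded above. So the iteration of \eqref{recursion} terminates, and we obtain the following result.

\begin{cor}\label{unroll}
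Every coefficient $f_\gamma(u)$ is a finite $\cP_0$-linear combination of the $c_{\gamma'}(f)$, $\gamma'\in\Gamma$.
\end{cor}

\begin{prop}\label{bij}
The map $f\mapsto(c_\gamma(f))_\gamma$ is a linear isomorphism from $\cS$ onto $\bigoplus_{\gamma\in\Gamma/W}\K$.
\end{prop}
\begin{proof}
It is injective by Corollary \ref{unroll}, because the charts are injective.

Let $u=(a,b)$ be generic with $b$ strictly dominant. It has a cell $(R_+,J)$ with $J=[(1,0),\xi]$ and $\xi$ in the open upper half-plane. By \eqref{iota}, $\iota_u$ is conjugation by the negative factor of $\Theta_{R_+,((1,0),\xi]}$. The charges of this factor have their second component in $Q_+\setminus0$. So for an element $f=f_0(x)y^\mu+\cdots$ as in Lemma \ref{lead},
\[
\iota_u(f)=f_0(x)y^\mu+(\text{terms with exponent of }y\text{ smaller than }\mu).
\]
Every $(\lambda,\nu)$ with $\nu\in L_+$ is a limit of such points $u$. Hence $c_{(\lambda,\nu)}(f)=0$ unless $\nu\leq\mu$, and $c_{(\lambda,\mu)}(f)$ is the coefficient of $Z^{(\lambda,\mu)}$ in $f_0(x)y^\mu$. Take for $f_0$ the $W_\mu$-orbit sums. Every $W$-orbit in $\Gamma$ contains a pair $(\lambda,\mu)$ with $\mu\in L_+$, and there are finitely many dominant weights below $\mu$. Surjectivity follows by induction on $\mu$.
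\end{proof}

\begin{defi}
The theta basis $\{\vartheta_\gamma\}_{\gamma\in\Gamma/W}$ of $\cS\simeq\SH$ is the basis dual to the functionals $c_\gamma$.
\end{defi}

\subsection{Positivity and duality}
Put $\cP=\Z_{\geq0}[v^{\pm1/n_L},\tau^{\pm1}]$, where $(L,L)\subset n_L^{-1}\Z$.

\begin{thm}\label{main}
The theta basis has the following properties.
\begin{itemize}
\item[{\bf (i)}] $\vartheta_{(\mu,0)}=m_\mu(x)$ and $\vartheta_{(0,\mu)}=D_\mu$ for $\mu\in L_+$.
\item[{\bf (ii)}] $\sigma\cdot\vartheta_\gamma=\vartheta_{\sigma\gamma}$ for $\sigma\in\GL_2(\Z)$. In particular the duality anti-involution maps $\vartheta_{(\lambda,\mu)}$ to $\vartheta_{(\mu,\lambda)}$.
\item[{\bf (iii)}] An element of $\cS$ has all its coefficients in $\cP$ in every chart if and only if it is a $\cP$-linear combination of the $\vartheta_\gamma$.
\item[{\bf (iv)}] $\vartheta_\gamma\vartheta_{\gamma'}$ is a finite $\cP$-linear combination of the $\vartheta_{\gamma''}$.
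\item[{\bf (v)}] The difference operator $\vartheta_\gamma\in\cS$, expanded in the monomials $x^\lambda y^\nu$, has all its coefficients in $\cP$.
\end{itemize}
\end{thm}
\begin{proof}
Part (ii) follows from Lemma \ref{cdef}. The case $\mu=0$ of the proof of Proposition \ref{bij} shows that $\vartheta_{(\lambda,0)}=m_\lambda(x)$. Applying $\sw$ gives the rest of (i).

For (iii) write $f=\sum c_\gamma(f)\vartheta_\gamma$. Each $c_\gamma(f)$ is a coefficient of $f$ in some chart, which gives one implication. The other is Corollary \ref{unroll}.

By (iii), $\iota_u(\vartheta_\gamma)$ and $\iota_u(\vartheta_{\gamma'})$ have coefficients in $\cP$. The same then holds for their product. Applying (iii) again proves (iv).

For (v) take generic points $u=(a,\delta b)$ with $a,b$ strictly dominant and $\delta>0$. Then $\iota_u$ is conjugation by the negative factor of $\Theta_{R_+,((1,0),(0,1)]}$. Each charge $(\beta,\beta')$ of this product has $\beta'\neq0$, so $\omega((\beta,\beta'),u)=(\beta',a)-\delta(\beta,b)>0$ for small $\delta$. The negative factor therefore tends to $1$ as $\delta\to0$. Thus every coefficient of $\vartheta_\gamma$ is a coefficient of some $\iota_u(\vartheta_\gamma)$.
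\end{proof}

By (iii), the $\vartheta_\gamma$ are, up to monomials in $v^{1/n_L}$ and $\tau$, exactly the indecomposable elements of the cone of elements that are positive in all charts. By (iv), they span a form of $\SH$ over $\Z[v^{\pm1/n_L},\tau^{\pm1}]$. The next result shows that the basis deforms the orbit sums in the quantum torus.

\begin{cor}
The coefficients of $\iota_u(\vartheta_\gamma)$ lie in $\cP_0$, and they are invariant under $v\mapsto v^{-1}$ and under $\tau\mapsto\tau^{-1}$. At $t=1$ and at $t=q$ the series $\iota_u(\vartheta_\gamma)$ reduces to $\sum_{\gamma'\in W\gamma}Z^{\gamma'}$.
\end{cor}
\begin{proof}
By iterating \eqref{recursion}, it suffices to show that the $n_j$ have the two symmetries and vanish at $\tau=-v^{\pm1}$. The series $B$ is invariant under $\tau\mapsto\tau^{-1}$ and equals $1$ at $\tau=-v^{\pm1}$, so the same holds for every $g(u)$. The anti-automorphism that inverts $v$ and fixes $\tau$ and the $Z^\gamma$ sends $B$ to $B^{-1}$. It therefore inverts $\Theta_{S,J}$ and $g(u)$, and it commutes with $\Ad(g(u))$.
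\end{proof}

\begin{rema}
For $R=A_1$ and $\varpi=\alpha/2$, put $z=x^{-\alpha}$. Then
\[
\vartheta_{(0,\varpi)}=y^\varpi+\frac{(1+v\tau z)(1+v\tau^{-1}z)}{(1-z)(1-v^2z)}\,y^{-\varpi},
\]
and a direct computation gives
\[
\vartheta_{(\varpi,\varpi)}\vartheta_{(-\varpi,\varpi)}=v^{-1}\vartheta_{(0,\alpha)}+v\,\vartheta_{(\alpha,0)}+\tau+\tau^{-1}+v+v^{-1}.
\]
This is the skein relation on the punctured torus, as in \cite{Bo}. In any rank, $\psi^{-1}m_\mu(x)\psi=\sw(D_\mu)$. So Theorem \ref{main}(v) also says that the Pieri coefficients of the Harish-Chandra series have positive expansions in the spectral variables.
\end{rema}

\section{Appendix on ordered products in quantum tori}

Let $M$ be a pointed monoid, with a fixed degree function. For $u\in V$ let $G_+(u)$, $G_0(u)$, $G_-(u)$ be the subgroups of $G_M$ whose charges $\gamma$ have $\omega(\gamma,u)$ positive, zero and negative. The group $G_0(u)$ normalizes the other two. The following lemma is standard; compare \cite{KS} and \cite{GHKK}.

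\begin{lem}\label{birk}
{\bf (i)} Each $g\in G_M$ is uniquely a product $g_+(u)g_0(u)g_-(u)$ of elements of these groups. If $g\in G_{M'}$ for a submonoid $M'$, then so are its factors.\\
{\bf (ii)} Up to a fixed degree, the factors depend only on the signs of finitely many $\omega(\gamma,u)$.\\
{\bf (iii)} Fix a degree, let $u'$ be close enough to $u$, and let $g_0(u)=g'_+g'_0g'_-$ be the factorization at $u'$. Then, up to that degree, $g_0(u')=g_0'$ and $g_-(u')=g_-'\,g_-(u)$.
\end{lem}
\begin{proof}
The coefficient of $Z^{-\gamma}$ in $g_+g_0g_-$ is the coefficient of $Z^{-\gamma}$ in the one factor that admits the charge $\gamma$, plus a polynomial in coefficients of lower degree. Induction on the degree gives (i) and (ii). For (iii) note that $g_\pm(u)\in G_\pm(u')$ up to the fixed degree, and use uniqueness.
\end{proof}

\begin{lem}\label{adpos}
Let $0\neq\gamma'\in\Gamma_0$ and $g=\prod_{k\geq1}\E(p_kZ^{-k\gamma'})$ with $p_k\in\cP_0$. Let $\gamma\in\Gamma$, and let $\epsilon=\pm1$ satisfy $\epsilon\,\omega(\gamma',\gamma)\geq0$. Then $\Ad(g^\epsilon)Z^\gamma$ has coefficients in $\cP_0$.
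\end{lem}
\begin{proof}
Put $z=Z^{-\gamma'}$ and $m=\omega(\gamma',\gamma)\in\Z$. Then $Z^\gamma z=v^{2m}zZ^\gamma$, so
\[
\Ad(g^\epsilon)Z^\gamma=\bigl(g(z)/g(v^{2m}z)\bigr)^\epsilon Z^\gamma .
\]
By \eqref{Eexpl}, the quotient is a product of factors $1+v^a\tau^bz^k$ and $(1-v^a\tau^bz^k)^{-1}$.
\end{proof}

The last result is the preservation of positivity theorem of Davison and Mandel \cite[Thm. 2.15]{DM}, in the case of a scattering diagram in a plane. Their $t$ is our $v$, their $\E(-pz)$ is our $\E(pz)$, and $\tau$ is accounted for by adding a central direction to the lattice.

\begin{thm}\label{DM}
Let $\gamma_1,\ldots,\gamma_n$ be nonzero elements of a pointed monoid in a rank two lattice on which $\omega$ is integral and nondegenerate. Assume $\omega(\gamma_j,\gamma_i)\geq0$ for $i<j$, and let $p_1,\ldots,p_n\in\cP_0$. Write
\[
\E(p_1Z^{-\gamma_1})\cdots\E(p_nZ^{-\gamma_n})=\prod_\gamma\E(p'_\gamma Z^{-\gamma}),
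\]
where on the right $\gamma$ stands to the left of $\gamma'$ if $\omega(\gamma,\gamma')>0$. Then all $p'_\gamma$ lie in $\cP_0$.
\end{thm}

The $p'_\gamma$ are sums of Donaldson-Thomas invariants of a quiver without potential, multiplied by monomials, and their positivity rests on the work of Meinhardt and Reineke \cite{MR}. The simplest case is the pentagon identity
\[
\E(Z^{-\gamma_1})\E(Z^{-\gamma_2})=\E(Z^{-\gamma_2})\E(Z^{-\gamma_1-\gamma_2})\E(Z^{-\gamma_1}),\qquad \omega(\gamma_2,\gamma_1)=1,
\]
which fixes the orientation.

\end{document}
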